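\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\P{{\bf P}}
\def\E{{\bf E}}
\def\ee{{\rm e}}
\def\eps{\varepsilon}
\def\qed{\hfill$\Box$\medskip}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\centerline{\Large\bf The speed of a saturated branching random walk}
\medskip
\centerline{\Large\bf in dimension two and higher}
\bigskip
\centerline{\tt   }
\bigskip

{\leftskip=2truecm\rightskip=2truecm\small
\noindent{\slshape\bfseries Summary.} Let a branching random walk of finite range evolve on a $d$-dimensional lattice with $N$ sites per unit volume, and merge the particles that meet. For $d\ge2$, we prove that the speed of the resulting front falls short of the speed of the free walk by
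$$\frac{\beta_*}{(\log N+\frac32(d+1)\log\log N)^2}+O\Big(\frac1{(\log N)^3}\Big),$$
with an explicit constant $\beta_*$. Brunet, Derrida, Mueller and Munier predicted such a formula in dimension one, with the coefficient $3$ in front of $\log\log N$. In higher dimensions the coefficient is different, and it depends on $d$ only. The result applies to spread-out oriented percolation, to branching random walks with local selection, and to a noisy F-KPP recursion on $\Z^d$.

\medskip
\noindent{\slshape\bfseries Keywords.} Branching random walk, Brunet--Derrida correction, noisy F-KPP front, oriented percolation.

\medskip
\noindent{\slshape\bfseries 2020 Mathematics Subject Classification.} 60J80, 60K35.
\par}

\section{Introduction}

A population whose density cannot exceed a large value $N$ invades space more slowly than the branching random walk that approximates it. We compute the difference in dimension $d\ge2$. A familiar case comes first, and the general setting after it.

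\begin{example}\label{ex:op}{\rm
Fix $d\ge2$ and $\lambda>1$. In spread-out oriented percolation on $\Z^d\times\Z_+$, each bond from $(x,n)$ to $(x',n+1)$ with $|x-x'|_\infty\le R$ is open with probability $\lambda/(2R+1)^d$, independently of the others. Let $M_n$ be the largest first coordinate of a point reached from the origin at time $n$, divided by $R$. Put $\psi_1(t):=\log(\lambda\,t^{-1}\sinh t)$, and let $t^*>0$ solve $\psi_1(t^*)=t^*\psi_1'(t^*)$.

If different paths never met, $M_n/n$ would converge to $\psi_1'(t^*)+O(1/R)$. Theorem \ref{t:main} gives the cost of their meetings. For large $R$, almost surely on the event of percolation, every limit point of $M_n/n$ equals
\begin{equation}\label{op}
\psi_1'(t^*)-\frac{\pi^2\,t^*\psi_1''(t^*)}{2\,(d\log R+\frac32(d+1)\log\log R)^2}+O\Big(\frac1{(\log R)^3}\Big).
\end{equation}
\qed}\end{example}

Here is the general model. Given integers $R,K\ge1$, the set of {\it sites} is the group $\Lambda:=R^{-1}\Z^d\times\Z/K\Z$. The first component $U(a)\in\R^d$ of a site $a$ is its position, and the second is its slot. There are $N:=KR^d$ sites per unit volume. Let $\Xi$ be a random finite subset of $\Lambda$, which we call a litter, and let $\Xi_{n,a}$, for $n\ge0$ and $a\in\Lambda$, be independent copies of it. The set of occupied sites evolves by
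$$\xi_0:=\{0\},\qquad \xi_{n+1}:=\bigcup_{a\in\xi_n}(a+\Xi_{n,a}).$$
Fix a unit vector $e\in\R^d$, and put $M_n:=\max_{a\in\xi_n}e\cdot U(a)$ and
$$\psi(\theta):=\log\E\sum_{a\in\Xi}\ee^{\theta\cdot U(a)}\quad(\theta\in\R^d),\qquad \psi_e(t):=\psi(te).$$

Our assumptions involve a single constant $C_0$. The first is that, for every site $a$ with $\P\{a\in\Xi\}>0$,
\begin{equation}\label{A1}
|U(a)|\le C_0,\qquad \P\{a\in\Xi\}\le C_0/N,\qquad \E(\#\Xi\mid a\in\Xi)\le C_0 .
\end{equation}
The second is that the walk is truly $d$-dimensional:
\begin{equation}\label{A2}
\nabla^2\psi(0)\ge C_0^{-1}\,{\rm Id}.
\end{equation}
The third is the usual condition for a pulled front:
\begin{equation}\label{A3}
\psi_e(t^*)=t^*\psi_e'(t^*)\quad\hbox{for some }t^*\in[C_0^{-1},C_0].
\end{equation}
Without merging, the speed in direction $e$ would be $\gamma:=\psi_e(t^*)/t^*$ (see Biggins \cite{Bi}).

\begin{theorem}\label{t:main}
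Let $d\ge2$, and assume $(\ref{A1})$--$(\ref{A3})$. Define
$$L_N:=\log N+\frac{3(d+1)}2\log\log N,\qquad v_N:=\gamma-\frac{\pi^2\,t^*\psi_e''(t^*)}{2L_N^2}.$$
There are $C$ and $N_0$, depending only on $d$ and $C_0$, such that for $N\ge N_0$ the process survives with positive probability and, almost surely on survival,
\begin{equation}\label{main}
\limsup_{n\to\infty}\Big|\frac{M_n}n-v_N\Big|\le\frac{C}{(\log N)^3}.
\end{equation}
\end{theorem}

Expanding $v_N$, we see that the speed is
$$\gamma-\frac{\pi^2t^*\psi_e''(t^*)}{2(\log N)^2}\Big(1-3(d+1)\frac{\log\log N}{\log N}+O\Big(\frac1{\log N}\Big)\Big).$$
Replacing $N$ by a constant multiple of $N$ changes $v_N$ by an amount of order $(\log N)^{-3}$. The error in (\ref{main}) therefore cannot be reduced under our assumptions.

\medskip
\noindent{\bf Example \ref{ex:op}} (continuation). Take $K=1$ and $N=R^d$. On compact sets, $\psi$ and its derivatives are within $O(1/R)$ of $\log\lambda+\sum_i\log(\theta_i^{-1}\sinh\theta_i)$ and its derivatives. The uniform law on a cube charges no hyperplane, so (\ref{A3}) holds for every $e$, and by compactness one $C_0$ serves for all $e$. This gives (\ref{op}). Since $M_n/n$ is Lipschitz in $e$, it also determines the convex hull of the rescaled cluster up to an error $O((\log R)^{-3})$.\qed

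\begin{example}\label{ex:cap}{\rm
Take a branching random walk on $\Z^d$ with a fixed reproduction law, a bounded number of children and bounded displacements, satisfying (\ref{A2}) and (\ref{A3}). After each generation, delete the surplus at every point that carries more than $N$ particles. Then (\ref{main}) holds.

The upper bound is a case of Proposition \ref{p:ub}. For the lower bound, send each child to a uniformly chosen slot in $\Z/N\Z$ and merge. This is our model with $R=1$ and $K=N$. It can be coupled with the capped walk so as to have no more particles at any point. Merging siblings changes $\psi$ and its derivatives by $O(1/N)$ only.\qed}\end{example}

\begin{example}\label{ex:fit}{\rm
In the same branching random walk, read the first coordinate as a fitness and the other $d-1$ as the location of a colony. Keep the $N$ fittest particles of each colony. This is the Brunet--Derrida selection model with migration. The maximal fitness satisfies (\ref{main}) with $e=(1,0,\dots,0)$, as we show at the end of Section \ref{s:lb}.\qed}\end{example}

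\begin{example}\label{ex:kpp}{\rm
Let $0<s<1$ and $f(u):=u+su(1-u)$. The Wright--Fisher stepping stone model with selection is the noisy F-KPP recursion
$$u_{n+1}(x)=\frac1N\,{\rm Bin}\Big(N,\;f\Big(\frac1{2d}\sum_{x'\sim x}u_n(x')\Big)\Big),\qquad x\in\Z^d,$$
where the binomial variables are conditionally independent. Equivalently, each individual picks one parent (with probability $1-s$) or two from the neighbouring colonies, and is marked if a chosen parent is marked. The ancestors of an individual evolve as $(\xi_n)$, with $R=1$ and $K=N$. This process never dies out, and (\ref{A3}) holds for every $e$. If $u_0(x)={\bf 1}_{\{x\cdot e\le0\}}$, then $\E u_n(x)=\P\{M_n\ge x\cdot e\}$. Hence the front moves at speed $v_N+O((\log N)^{-3})$.\qed}\end{example}

The earlier work on this question is mostly one-dimensional. Brunet and Derrida \cite{BD} predicted the term of order $(\log N)^{-2}$. Brunet, Derrida, Mueller and Munier \cite{BDMM} then predicted that $\log N$ should be replaced by $\log N+3\log\log N$; see also the discussion in Pain \cite{Pa}. Gantert, Hu and Shi \cite{GHS} proved that a branching random walk killed below the line of slope $\gamma-\pi^2t^*\psi_e''(t^*)/(2L^2)$ survives with probability $\ee^{-(1+o(1))L}$. From this, B\'erard and Gou\'er\'e \cite{BG1} deduced the Brunet--Derrida term for the walk with $N$ particles. Mueller, Mytnik and Quastel \cite{MMQ} obtained that term for the F-KPP equation with white noise, with an error $O(\log\log N/(\log N)^3)$. Maillard \cite{Ma} confirmed the finer prediction for $N$-particle branching Brownian motion, over times of order $(\log N)^3$ and from prepared initial conditions.

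In higher dimensions, Maillard and Penington \cite{MP} showed that a walk with weak competition spreads, to leading order, like the free walk. Berestycki and Zhao \cite{BZ} met the transverse scale $(\log N)^{3/2}$ in a system whose {\it total} size is $N$. Noisy fronts with transverse directions have also been studied numerically \cite{Mo,MSS,NCM}. We know of no earlier proof of the $(\log N)^{-2}$ term for a locally regulated system in dimension $d\ge2$, and we have not seen the coefficient $3(d+1)/2$ predicted.

The coefficient can be guessed as follows. By \cite{GHS}, a particle at the front has a chance of about $\ee^{-L}$ to found a line that outruns the slope $\gamma-\pi^2t^*\psi_e''(t^*)/(2L^2)$. Each success advances the front by a bounded amount. Changing $L$ by one changes the slope by about $L^{-3}$, so one success is needed in each period of length $L^3$. During such a period, a line of descent can move sideways by $L^{3/2}$ at a bounded cost. The number of trials within reach is thus $NL^3L^{3(d-1)/2}$, and equating it to $\ee^L$ gives $L_N$.

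Our proof borrows several tools. The sine weights and the second moment computation on the time scale $L^3$ come from Kesten \cite{Ke} and from Berestycki, Berestycki and Schweinsberg \cite{BBS}. The complex exponent is that of \cite{BD,BG2}. Bounding a speed by counting exceptional particles is an idea of Pemantle \cite{Pe}, used in \cite{BG1}. The comparison with oriented percolation follows Bramson, Durrett and Swindle \cite{BDS}. Two further ingredients handle the transverse directions: a ladder decomposition along curved surfaces, and a fractional moment bound on collisions.

We do not treat continuous time or unbounded range, and our lower bound needs at least one transverse direction.

Section \ref{s:lin} changes coordinates and states the random walk estimates. Sections \ref{s:ub} and \ref{s:lb} prove the two halves of Theorem \ref{t:main}. The estimates for the walk in a slab are proved in the appendix.

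\section{A linear transformation}\label{s:lin}

We write $k:=d-1$ and $q:=\frac32(d+1)=3+\frac32k$. Unless stated otherwise, $c$, $C$ and the constants in $O(\cdot)$ depend only on $d$ and $C_0$. The integer $N$ is always large.

An exponential tilt with $|\theta|\le C_0$ changes the intensity of $\Xi$ by bounded factors. Hence $c\,{\rm Id}\le\nabla^2\psi(\theta)\le C\,{\rm Id}$ for such $\theta$. Taylor's formula at $t^*$ and (\ref{A3}) then give $c\le\psi(0)\le C$.

Let $\Sigma:=\nabla^2\psi(t^*e)$, and choose a $k\times d$ matrix $P$ with $P\Sigma e=0$ and $P\Sigma P^\top={\rm Id}$. A particle $u$ of generation $|u|=n$ at position $U$ receives the coordinates
$$X(u):=t^*(e\cdot U-\gamma n),\qquad Y(u):=P\big(U-n\nabla\psi(t^*e)\big).$$
For fixed $n$ this is an affine bijection, whose linear part and its inverse have norm at most $C$. Define a random vector $(S_1,Y_1)$ by
$$\E f(S_1,Y_1)=\E\sum_{|u|=1}\ee^{X(u)}f(X(u),Y(u)).$$
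It is centred, and for some $r\le C$,
\begin{equation}\label{step}
\begin{gathered}
\E S_1^2=\sigma^2:=(t^*)^2\psi_e''(t^*),\qquad \E(S_1Y_1)=0,\\
\E(Y_1Y_1^\top)={\rm Id},\qquad |S_1|+|Y_1|\le r-1 .
\end{gathered}
\end{equation}

Given a large integer $L$, we put
$$T:=L^3,\qquad m:=L^2,\qquad \eps_0:=\frac{\pi^2\sigma^2}{2L^2},$$
and we take $\eps\in[\eps_0,2\eps_0]$. The {\it height} of $u$ is $h(u):=h_0+X(u)+\eps|u|$, where $h_0$ is a constant. From now on, particles are located by $(h(u),Y(u))$. Under $\P_z$, let $Z_n=(H_n,Y_n)$ be the random walk started at $z$ with steps distributed as $(S_1+\eps,Y_1)$.

We shall use the spinal decomposition (Lyons \cite{Ly}). For the walk without merging, started from one particle at $z=(h,y)$, and for any $F(u)\ge0$ that depends on $u$ and on the first $n$ generations,
\begin{equation}\label{spine}
\E\sum_{|u|=n}\ee^{h(u)}F(u)=\ee^{h+\eps n}\,\widehat\E_z F(u_n).
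\end{equation}
Under $\widehat\P_z$, the spine $(u_j)$ takes independent steps. A step equals $a\in\Lambda$ with probability $\ee^{t^*e\cdot U(a)-\psi_e(t^*)}\P\{a\in\Xi\}$, so the coordinates of the spine follow $(Z_j)$. Given these steps, the litters along the spine are independent copies of $\Xi$, each conditioned to contain the step taken. All other particles reproduce as usual.

The next lemma provides approximate eigenfunctions for $Z$.

\begin{lemma}\label{l:taylor}
Let $\nu=\pi/L$ or $\nu=\pi/(L+4r)$, and put
$$\kappa:=\frac{\nu^2\E S_1^3/6-\eps}{\sigma^2},\qquad\beta:=\kappa+{\rm i}\nu,\qquad\vartheta:=\eps_0-\frac{\sigma^2\nu^2}2\in\Big[0,\frac CT\Big].$$
There is a real vector $\zeta=O(L^{-2})$ such that, for every complex $C^3$ function $g$ on $\R^k$,
\begin{align*}
\ee^{\eps_0}\,\E\big[\ee^{\beta(S_1+\eps)}g(y+Y_1)\big]
={}&(1+\vartheta)g(y)+\zeta\cdot\nabla g(y)+\tfrac12\Delta g(y)\\
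&+O(L^{-4}g_0+L^{-3}g_1+L^{-1}g_2+g_3),
\end{align*}
where $g_i:=\sup_{|y'-y|\le r}|\nabla^ig(y')|$.
\end{lemma}

\noindent{\it Proof.} We have $\kappa=O(L^{-2})$. The choice of $\kappa$ cancels the imaginary terms of order $L^{-3}$ in
$$\log\E\,\ee^{\beta(S_1+\eps)}=\beta\eps+\frac{\sigma^2\beta^2}2+\frac{\beta^3\E S_1^3}6+O(L^{-4})=-\frac{\sigma^2\nu^2}2+O(L^{-4}).$$
By (\ref{step}), we also have
$$\E[\ee^{\beta(S_1+\eps)}Y_1]=-\tfrac12\nu^2\E(S_1^2Y_1)+O(L^{-3}),\qquad
\E[\ee^{\beta(S_1+\eps)}Y_1Y_1^\top]={\rm Id}+O(L^{-1}).$$
It remains to expand $g$ to second order.\qed

The two values of $\nu$, each with its own $\kappa$, give two functions:
$$\phi(h):=\ee^{\kappa h}\sin\frac{\pi h}L,\qquad \bar\phi(h):=\ee^{\kappa h}\sin\frac{\pi(h+2r)}{L+4r}.$$
Put $\ell(h):=(1+\min\{h,L-h\})/L$ for $h\in[0,L]$. The function $\bar\phi$ is non-negative on $[-2r,L+2r]$. It is of order $\ell$ on $[0,L]$, and of order $1/L$ on $[-r,0]\cup[L,L+r]$. The function $\phi$ is non-negative on $[0,L]$, and non-positive on those two intervals.

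For real $g$, for $h\in[0,L]$ and for $f\in\{\phi,\bar\phi\}$, taking imaginary parts in Lemma \ref{l:taylor} gives
\begin{equation}\label{real}
\begin{split}
\ee^{\eps_0}\E_{(h,y)}[f(H_1)g(Y_1)]={}&f(h)\big[(1+\vartheta)g(y)+\tfrac12\Delta g(y)\big]\\
&+O(L^{-4}g_0+L^{-2}g_1+L^{-1}g_2+g_3).
\end{split}
\end{equation}
Note that $\vartheta=0$ when $f=\phi$.

Finally, let $\tau:=\inf\{n:H_n\notin[0,L]\}$, and define
$$p_n(z,f):=\ee^{\eps_0n}\,\E_z[f(Z_n);\,\tau>n],\qquad I_n:=\frac T{n+1}.$$
We identify a set with its indicator, and write $x$ for the height variable in the argument $f$.

\begin{lemma}\label{l:slab}
The following bounds hold for $z=(h,y)\in[0,L]\times\R^k$ and $0\le n\le T$.
\begin{itemize}
\item[\rm(a)] We have $p_n(z,\ell)\le C\ell(h)$ and $p_n(z,1)\le C$. If $n\ge m$, then $p_n(z,1)\le C\ell(h)$.
\item[\rm(b)] If $n\ge3m$, and $Q$ is a unit cube containing a point of height $h'\in[0,L]$, then
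$$p_n(z,Q)\le C\,\ell(h)\,\ell(h')\,L^{-1}n^{-k/2}.$$
\item[\rm(c)] For each fixed $\rho>0$,
$$\sum_{n=0}^TI_n^{1/3}p_n(z,\ee^{-\rho x})\le C_\rho(1+L-h),\qquad
\sum_{n=0}^TI_n^{1/3}p_n(z,\ee^{-\rho(L-x)})\le C_\rho(1+h).$$
\end{itemize}
\end{lemma}

The proof is in the appendix. Part (b) is the delicate one, because $S_1$ and $Y_1$ are uncorrelated but need not be independent.

\section{Proof of Theorem \ref{t:main}: the upper bound}\label{s:ub}

The upper bound does not depend on how the density is regulated.

\begin{proposition}\label{p:ub}
Start with one particle in $\R^d$. Given the past, let each particle have children whose displacements have a fixed intensity measure. Assume that this measure is carried by the ball of radius $C_0$, and that its log-Laplace transform $\psi$ satisfies $(\ref{A2})$ and $(\ref{A3})$. After each round of births, delete particles in any non-anticipating way that leaves at most $N$ in each cube $x+[0,1)^d$, $x\in\Z^d$. Then, almost surely,
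$$\limsup_{n\to\infty}M_n/n\le v_N+C(\log N)^{-3}.$$
\end{proposition}

This covers $(\xi_n)$: at each occupied site, keep one of the particles born there.

\medskip
\noindent{\it Proof.} Let $B\ge1$ be a constant to be chosen. Until we choose it, the other constants do not depend on $B$, and $N$ is large in terms of $B$. Take $L:=\lceil L_N+B\rceil$, $\eps:=\eps_0$ and $h_0:=0$. Then
\begin{equation}\label{count}
NT^{1+k/2}=NL^q\le C\ee^{L-B}.
\end{equation}

We first bend the level sets of the height. Put
$$\chi(y):=(1+|y|^2/T)^{1/2}-1,\qquad s(h,y):=h+\chi(y),\qquad F(h,y):=\ee^{s-\chi(y)/2}\,\bar\phi(s).$$
We have $|\nabla^i\chi|\le CT^{-i/2}$ for $i=1,2,3$. In particular, $s$ changes by at most $r$ from parent to child.

Take $\nu=\pi/(L+4r)$ and $g:=\ee^{(\beta+1/2)\chi}$, so that $F=\ee^h\,{\rm Im}(\ee^{2{\rm i}r\nu}\ee^{\beta h}g(y))$. Then $g_i\le CT^{-i/2}|g(y)|$, and
$$\frac{\nabla g}g=(\beta+\tfrac12)\nabla\chi,\qquad \frac{\Delta g}g=(\beta+\tfrac12)\Delta\chi+(\beta+\tfrac12)^2|\nabla\chi|^2 .$$
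Since $\beta=O(1/L)$, the right-hand side in Lemma \ref{l:taylor} equals $(1+\vartheta'+O(L^{-4}))\,g(y)$, where $\vartheta'$ is real and $|\vartheta'|\le C/T$. For a particle at $(h,y)$ with $-r\le s\le L$, the expected sum of $F$ over its children is therefore
\begin{equation}\label{super}
(1+\vartheta')F(h,y)+O(L^{-4})\,\ee^{s-\chi(y)/2}\le\ee^{\delta}F(h,y).
\end{equation}
Here we used $\bar\phi(s)\ge c/L$, and $\delta:=C/T$ with $C\ge1$. Moreover, $F\ge0$ at each of these children.

Next we define a ladder. From now on only undeleted particles are counted. Seen from a particle $u$, a descendant $w$ has the coordinates
$$\big(L-B+h(w)-h(u),\;Y(w)-Y(u)\big),$$
at which we evaluate $s$, $\chi$ and $F$. Call $w$ a {\it successor} of $u$ if it is the first particle on the line from $u$ to $w$ with $s>L$. We claim that, for a suitable $B$ and given the past up to generation $|u|$,
\begin{equation}\label{half}
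\E\sum_{w\ {\rm successor\ of}\ u}\ee^{(h(w)-h(u))/2-\delta(|w|-|u|)}\le\frac12 .
\end{equation}

Consider the descendants of $u$ in generation $|u|+n$ that have no successor of $u$ among their strict ancestors. Let $A_n$, $D_n$ and $E_n$ be the expected sums of $F$ over those with $0\le s\le L$, with $-r\le s<0$, and with $s>L$, respectively. A particle with $s\ge0$ has a parent with $s\ge-r$. So (\ref{super}) gives $A_{n+1}+E_{n+1}\le\ee^\delta(A_n+D_n)$, whence
$$\sum_{n\ge1}\ee^{-\delta n}E_n\le A_0+\sum_{n\ge0}\ee^{-\delta n}D_n .$$

The first term is $A_0=F(L-B,0)\le CB\ee^{L-B}/L$. For $D_n$ we use the bound on the density. On the layer $\{-r\le s<0\}$ we have $F\le CL^{-1}\ee^{-\chi(y)/2}$. The layer holds at most $CN$ particles above each unit cube of $\R^k$. Consequently,
$$D_n\le\frac{CN}L\int_{\R^k}\ee^{-\chi(y)/2}\,{\rm d}y\le\frac{CNT^{k/2}}L .$$
Since $\sum_n\ee^{-\delta n}\le2T$, it follows from (\ref{count}) that $\sum_n\ee^{-\delta n}E_n\le CB\ee^{L-B}/L$.

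A successor $w$ satisfies $F\ge cL^{-1}\ee^{L-\chi/2}$ and $h(w)-h(u)\le B+r-\chi$. Thus
$$\ee^{(h(w)-h(u))/2}\le C\ee^{B/2}L\ee^{-L}F.$$
The left-hand side of (\ref{half}) is then at most $CB\ee^{-B/2}$. We fix $B$ so that this is at most $\frac12$.

The {\it ladder particles} are the initial particle, its successors, their successors, and so on. By (\ref{half}), the sum of $\ee^{h(u)/2-\delta|u|}$ over all ladder particles has mean at most $2$. Hence $h(u)-2\delta|u|$ is almost surely bounded above on the ladder. Any other particle has $s\le L$ when seen from its last ladder ancestor, so it is at most $B$ higher than that ancestor. We conclude that
$$\limsup_{n\to\infty}\frac1n\max_{|u|=n}X(u)\le-\eps_0+2\delta .$$
As $X=t^*(e\cdot U-\gamma n)$ and $L=L_N+O(1)$, this is the required bound.\qed

\begin{remark}{\rm
Suppose that the particles are also confined to a tube $\{|Y|\le w\}$, where $1\le w\le(\log N)^{3/2}$. The same proof with $\chi=0$ gives $D_n\le CNw^k/L$. The bound then holds with $L_N$ replaced by $\log N+3\log\log N+k\log w$. So the speed of Theorem \ref{t:main} cannot be attained in a tube of width $o((\log N)^{3/2})$.}
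\end{remark}

\section{Proof of Theorem \ref{t:main}: the lower bound}\label{s:lb}

We use the following consequence of the contour argument.

\begin{fact}\label{f:perc}{\bf (Durrett \cite{Du}, Theorem 4.1)}
There is $\delta_0>0$ with the following property. Let each point $(i,j)\in\Z\times\Z_+$ with $i+j$ even be open or closed. Suppose that every finite set $\mathcal I$ of points at mutual $\ell^\infty$-distance more than $4$ is entirely closed with probability at most $\delta_0^{\#\mathcal I}$. Then, with positive probability, there is an infinite open path from $(0,0)$ with steps $(i,j)\to(i\pm1,j+1)$.
\end{fact}

Four constants $\eta\in(0,\frac14)$ and $b,J,A\ge1$ will be chosen, in this order, and then $N$ will be taken large. Put
$$L:=\lfloor L_N-A\rfloor,\qquad\eps:=\eps_0+b/T .$$
Since $L\ge\log N$ for large $N$,
\begin{equation}\label{dilute}
\ee^LL^{-q}\le\ee^{-A}N .
\end{equation}
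Fix a unit vector ${\bf u}\in\R^k$. For $i\in\Z$, let $y_i:=i\sqrt T\,{\bf u}$ and
$$\mathcal B_i:=[\eta L,(1-\eta)L]\times\{|y-y_i|\le\sqrt T\},\qquad
\mathcal R_i:=[0,L]\times\{|y-y_i|\le2\sqrt T\}.$$
The {\it mass} of a set of sites or particles, at a given time, is the sum of $\ee^h$ over it. A set of sites is {\it $i$-good} if it lies in $\mathcal B_i$ and its mass is between $J\ee^L/L$ and $2J\ee^L/L$.

\begin{proposition}\label{p:block}
The constants can be chosen so that the following holds for large $N$. Let $G$ be $i$-good at time $n$. With probability at least $1-\delta_0$, the sites reached from $G$ at time $n+T$, along paths that stay in $\mathcal R_i$, include an $(i-1)$-good set and an $(i+1)$-good set.
\end{proposition}

We may take $i=n=0$. Let $\mathcal M$ be the mass of $G$. Start a branching random walk without merging from each site of $G$, and kill the particles that leave $\mathcal R_0$. Call a particle {\it clean} if neither it nor any of its ancestors shares a site with another particle of the same generation.

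The clean particles of a generation occupy distinct sites. We may therefore let a clean particle at site $a$ and time $n$ use the litter $\Xi_{n,a}$, and give fresh independent litters to all the others. In this coupling, the site of every clean particle is reached from $G$ inside $\mathcal R_0$.

Fix one of the two targets, say $\mathcal B_1$; the other is treated in the same way. Let $W$ be the mass of the particles of generation $T$ in $\mathcal B_1$. Let $W'$ be the mass of those among them that are not clean. We estimate $\E W$, ${\rm Var}\,W$ and $\E W'$.

\begin{lemma}\label{l:mean}
One can choose $\eta$ and $b$, depending only on $d$ and $C_0$, so that $\E W\ge3\mathcal M$.
\end{lemma}

\noindent{\it Proof.} Fix $z=(h,y)\in\mathcal B_0$. Let $p'_n\le p_n$ be defined like $p_n$, with killing outside $\mathcal R_0$. Put $v:=(y_1-y)/\sqrt T$, so that $|v|\le2$, and let
$$\Omega(y'):=(1-|y'|^2)_+^4,\qquad g^{(n)}(y'):=\Omega\Big(\frac{y'-y}{\sqrt T}-\frac nT\,v\Big).$$
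At a point where $\omega:=1-|y'|^2$ is positive, we have
$$\tfrac12\Delta\Omega-v\cdot\nabla\Omega\ge24\omega^2-(4k+40)\omega^3\ge-C\omega^4=-C\Omega .$$
Therefore $g^{(n+1)}+\frac12\Delta g^{(n+1)}\ge(1-C/T)g^{(n)}-CT^{-2}$. By (\ref{real}), for $h'\in[0,L]$,
$$\ee^{\eps_0}\E_{(h',y')}[\phi(H_1)g^{(n+1)}(Y_1)]\ge(1-C/T)\,\phi(h')g^{(n)}(y')-CL^{-7/2}.$$
For $n<T$, the product $\phi\,g^{(n+1)}$ is non-positive wherever the walk can land on leaving $\mathcal R_0$. So killing can only increase the left-hand side. Iterating, and using $p_n(z,1)\le C$, we get
$$p'_T(z,\phi\,g^{(T)})\ge c\,\phi(h)-CL^{-1/2}.$$

The function $g^{(T)}$ vanishes outside $\{|y'-y_1|\le\sqrt T\}$. At heights in $[0,L]$ outside $[\eta L,(1-\eta)L]$, we have $\phi\le C\eta$. By Lemma \ref{l:slab}(a), these heights contribute at most $C\eta\,\ell(h)\le C\eta\,\phi(h)$. None of these constants depends on $\eta$ or $b$, and $\phi(h)\ge\eta$. Taking $\eta$ small, we obtain $p'_T(z,\mathcal B_1)\ge c\eta$ for large $N$. Now (\ref{spine}) gives $\E W\ge c\eta\,\ee^b\mathcal M$, and we take $b$ large.\qed

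From here on, constants may depend on $\eta$ and $b$, but not on $J$ or $A$. Observe that ${\bf 1}_{\mathcal B_1}\le C\ell$, and that $\ee^{(\eps-\eps_0)n}\le C$ for $n\le T$.

\begin{lemma}\label{l:var}
We have ${\rm Var}\,W\le C\mathcal M^2/J$.
\end{lemma}

\noindent{\it Proof.} The contributions $W_a$ of the sites $a\in G$ are independent. Let $a$ be located at $z=(h,y)$. By (\ref{spine}) and Lemma \ref{l:slab}(a), a particle at height $h'$, in any generation, contributes on average at most $C\ee^{h'}\ell(h')$ to $W$.

Given the spine, the mean number of siblings of $u_i$ is at most $C_0$, by (\ref{A1}). They lie within distance $2r$ of $Z_i$. On the event that $u_T$ is counted in $W_a$, the conditional mean of $W_a$ given the spine is thus at most $C\sum_{i\le T}\ee^{H_i}\ell(H_i)$. We apply (\ref{spine}), the Markov property at time $i$, and parts (a) and (c) of Lemma \ref{l:slab}:
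$$\E W_a^2\le C\ee^h\sum_{i\le T}p_i(z,\ee^x\ell^2)\le\frac{C\ee^{h+L}}{L^2}\sum_{i\le T}p_i(z,\ee^{-(L-x)/2})\le\frac{C\ee^{h+L}}L .$$
Summing over $a$ gives ${\rm Var}\,W\le C\mathcal M\ee^L/L\le C\mathcal M^2/J$.\qed

We come to the main estimate. A particle that gets close to height $L$ produces a cluster which, for a while, is much denser than $N$. Counting colliding pairs would give these clusters too much weight. We use instead a small power of the density seen from the spine.

\begin{lemma}\label{l:loss}
With $\alpha:=1/(3q)$, we have $\E W'\le C(J\ee^{-A})^\alpha\mathcal M$.
\end{lemma}

\noindent{\it Proof.} For all $0\le n\le T$, and in the notation of Lemma \ref{l:slab}(b),
$$p_n(z,Q)\le C\,\ell(h)\,\ell(h')\,L^{-1}T^{-k/2}I_n^q .$$
For $n\ge3m$ this follows from that lemma. For $n<3m$ it follows from $p_n\le C$, because $\ell\ge1/L$ and $I_n\ge L/3$. By (\ref{spine}), a particle at height $h$ has therefore, on average, at most
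\begin{equation}\label{dens}
C\,\ee^{h}\ell(h)\,L^{1-q}\,(1+h')\,\ee^{-h'}\,I_n^q
\end{equation}
descendants $n$ generations later within distance $r$ of a given point of height $h'\in[0,L]$.

Fix $a\in G$, located at $z$. Apply (\ref{spine}) to the walk started at $a$, while the walks from the other sites of $G$ run independently. Condition on the sites visited by the spine, and suppose that $\tau>T$. Let $\pi_j$ be the conditional probability that another particle occupies the site of $u_j$ at time $j$.

Such a particle is not a sibling of $u_j$, since a litter is a set. Its parent is thus off the spine, and within distance $r$ of $Z_j$. By (\ref{A1}), $\pi_j$ is at most $C_0/N$ times the mean number of off-spine particles of generation $j-1$ within that distance. Each of these descends from another site of $G$, or from a sibling of some $u_i$ with $1\le i<j$.

We sum (\ref{dens}) over these ancestors. The sum of $\ee^h\ell(h)$ over $G$ is at most $2J\ee^L/L$. Over the siblings of $u_i$, its conditional mean is at most $C\ee^LL^{-1}\ee^{-(L-H_i)/2}$. Using (\ref{dilute}) and $I_{n-1}\le2I_n$, we find
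$$\pi_j\le CJ\ee^{-A}\,\ee^{-H_j/2}\Big[I_j^q+\sum_{1\le i<j}\ee^{-(L-H_i)/2}I_{j-i}^q\Big].$$
Since $\pi_j\le1$, we have $\pi_j\le\pi_j^\alpha$. The subadditivity of $t\mapsto t^\alpha$ then gives
\begin{equation}\label{frac}
\pi_j\le C(J\ee^{-A})^\alpha\,\ee^{-\alpha H_j/2}\Big[I_j^{1/3}+\sum_{1\le i<j}\ee^{-\alpha(L-H_i)/2}I_{j-i}^{1/3}\Big].
\end{equation}

The mean contribution of $a$ to $W'$, divided by the mass of $a$, is at most
$$C\ee^{\eps_0T}\,\widehat\E_z\Big[\ell(H_T)\sum_{j=1}^T\pi_j\,;\ \tau>T\Big].$$
We insert (\ref{frac}) and apply the Markov property at time $j$. By Lemma \ref{l:slab}(a), the part of the path after time $j$ gives a factor $C\ell(H_j)$. Also $\ell(x)\ee^{-\alpha x/2}\le CL^{-1}\ee^{-\alpha x/4}$. The last display is therefore at most
$$C(J\ee^{-A})^\alpha\Big[\Psi(z)+\sum_{i\le T}p_i\big(z,\ee^{-\alpha(L-x)/2}\,\Psi\big)\Big],$$
where
$$\Psi(z):=\frac1L\sum_{n\le T}I_n^{1/3}p_n(z,\ee^{-\alpha x/4}).$$
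The first bound in Lemma \ref{l:slab}(c) gives $\Psi(x,y)\le C(1+L-x)/L$. The bracket is thus at most
$$C+\frac CL\sum_{i\le T}p_i(z,\ee^{-\alpha(L-x)/4}),$$
which is bounded, by the second bound in Lemma \ref{l:slab}(c). We finish by summing over $a\in G$.\qed

\noindent{\it Proof of Proposition \ref{p:block}.} By the three lemmas and the inequalities of Chebyshev and Markov,
$$\P\{W-W'<\mathcal M\}\le\P\{W<2\mathcal M\}+\P\{W'>\mathcal M\}\le\frac CJ+C(J\ee^{-A})^\alpha .$$
We choose $J$, and then $A$, so that this is at most $\delta_0/2$. When $W-W'\ge\mathcal M$, the clean particles in $\mathcal B_1$ occupy distinct sites of total mass at least $J\ee^L/L$. Each of these sites has mass at most $\ee^{(1-\eta)L}\le\ee^L/L$, so some of them form a $1$-good set. The same applies to $\mathcal B_{-1}$.\qed

\noindent{\it Proof of Theorem \ref{t:main}: the lower bound.} We first need one good set. By inclusion--exclusion and (\ref{A1}),
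$$\E(\#\xi_{n+1}\mid\xi_n)\ge\ee^{\psi(0)}\,\#\xi_n\,(1-C_0\#\xi_n/N).$$
Recall that $\psi(0)\ge c$. As long as $\#\xi_n\le c'N$, for a small constant $c'$, the population therefore has a positive probability of growing by a factor $1+c'$ in one step. Hence $\P\{\#\xi_{n_0}>c'N\}>0$ for some $n_0\le C\log N$.

All the sites of $\xi_{n_0}$ satisfy $|X|+|Y|\le CL\le\sqrt T$. With positive probability, at least $cN/L$ of them have $X$ in one fixed interval of length one. We choose $h_0$ so that this interval corresponds to the heights $[(1-\eta)L-1,(1-\eta)L]$. Since $N\ge\ee^{L/2}$, the mass of these sites exceeds $J\ee^L/L$. So $\xi_{n_0}$ contains a $0$-good set with positive probability, and we condition on this event.

Say that $(i,j)$ is {\it reached} if $\xi_{n_0+jT}$ contains an $i$-good set, and in that case select one by a fixed rule. Declare $(i,j)$ closed if it is reached and the event of Proposition \ref{p:block} fails for the selected set. Declare it open otherwise.

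Given the history up to time $n_0+jT$, each $(i,j)$ is closed with probability at most $\delta_0$. Points $(i,j)$ and $(i',j)$ with $|i-i'|>4$ use disjoint families of litters, because $\mathcal R_i\cap\mathcal R_{i'}=\emptyset$. Conditioning level by level, we see that Fact \ref{f:perc} applies.

Every point of an open path from $(0,0)$ is reached. With positive probability, there is thus an occupied site of non-negative height at all times $n\ge n_0$. In other words, the event
$$\mathcal A:=\Big\{\liminf_{n\to\infty}M_n/n\ge\gamma-\eps/t^*\Big\}$$
has positive probability. Note that $\gamma-\eps/t^*=v_N+O((\log N)^{-3})$.

Each occupied site starts a copy of the process which is contained in the original one. On $\{\xi_n\ne\emptyset\}$, the conditional probability of $\mathcal A$ given the past is therefore at least $\P(\mathcal A)$. By L\'evy's zero--one law, $\mathcal A$ holds almost surely on survival. This last step applies equally to any process that dominates ours from each of its particles, as in Examples \ref{ex:cap} and \ref{ex:fit}.\qed

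\noindent{\it Proof of the claim in Example \ref{ex:fit}.} Proposition \ref{p:ub} gives the upper bound. For the lower bound, give each child a uniform slot, and call a pair (colony, slot) a {\it place}. Keep only the fittest particle at each place, first within each litter and then overall. Index the litters by time and place. At most $N$ particles remain in each colony. By induction, the two systems can be coupled so that the $j$-th fittest of them is never fitter than the $j$-th fittest in the same colony in Example \ref{ex:fit}. Moreover, if a path reaches a site, then the place of that site holds a particle that is at least as fit.

The proof above applies to this system after four changes.
\begin{enumerate}
\item The sites of a good set must have distinct places. To obtain the first good set, we count occupied places instead of sites.
\item A particle ceases to be clean when it shares its place with another particle of equal or greater height. Clean particles then have distinct places, as the coupling requires.
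\item In Lemma \ref{l:loss}, we sum (\ref{dens}) over the sites of the spine's place that have height $h'\ge H_j$. The sum of $(1+h')\ee^{-h'}$ over these sites is at most $C\ee^{-H_j/2}$, so the bound on $\pi_j$ is unchanged.
\item Two sites with the same place and with heights in $[0,L]$ have $Y$-coordinates within $CL<\sqrt T$ of each other. Points $(i,j)$ and $(i',j)$ with $|i-i'|>4$ therefore still use disjoint families of litters.\qed
\end{enumerate}

\section{Appendix. Proof of Lemma \ref{l:slab}}

{\bf Two estimates over $m$ steps.} Let $(V_n)$ be a real random walk whose steps are bounded by $r$, with variance at least $c$ and mean $O(L^{-2})$. Let it start at $h\in[0,L]$, and let $\tau'$ be its exit time from $[-1,L+1]$. Then
\begin{equation}\label{ruin}
\P\{\tau'>m\}\le C\ell(h).
\end{equation}
To see this, put $\varsigma:=\tau'\wedge m$ and $V':=V+r+1$. Up to time $\varsigma$, we have $0\le V'\le CL$, and $(V')^2$ has drift at least $c/2$. Also $\E V'_\varsigma\le h+C$. Hence $\frac c2\E\varsigma\le\E(V'_\varsigma)^2\le CL(1+h)$. Markov's inequality gives $\P\{\tau'>m\}\le C(1+h)/L$, and the bound with $L-h$ follows by symmetry.

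Now tilt the steps of $Z$ by $\ee^{\theta\cdot Y_1}$, where $|\theta|\le C/L$. The normalizing factor over $m$ steps is bounded. Because $\E(S_1Y_1)=0$, the tilted height still has drift $O(L^{-2})$. We apply (\ref{ruin}) under the $2k$ tilts in which $\theta$ is $\pm\sqrt k/L$ times a coordinate vector, and obtain
\begin{equation}\label{ruin2}
\E_z[\ee^{|Y_m-y|/L};\,\tau>m]\le C\ell(h).
\end{equation}

Esseen's inequality \cite{Es} states that a random vector $V$ in $\R^d$ satisfies
$$\P\{V\in Q\}\le C(d,\delta)\int_{|t|\le\delta}|\E\,\ee^{{\rm i}t\cdot V}|\,{\rm d}t$$
for every unit cube $Q$ and every $\delta>0$. The tilted steps are bounded and uniformly non-degenerate. Their characteristic function therefore has modulus at most $\ee^{-c|t|^2}$ for $|t|\le c$. Let $y_Q$ be the transverse coordinate of the centre of $Q$. Taking $\theta$ of length $1/L$ in the direction of $y_Q-y$, we get
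\begin{equation}\label{local}
\P_z\{Z_m\in Q\}\le CL^{-d}\,\ee^{-|y-y_Q|/L}.
\end{equation}

\medskip
\noindent{\bf Proof of (a).} We use (\ref{real}) with $g=1$. As $\bar\phi\ge c/L$ on $[0,L]$, it gives $\ee^{\eps_0}\E_z\bar\phi(H_1)\le(1+C/T)\bar\phi(h)$. Since $\bar\phi\ge0$ at the exit points, we obtain $p_n(z,\bar\phi)\le C\bar\phi(h)$ for $n\le T$. This is the first bound.

For $n\le m$, we have $p_n(z,1)\le\ee^{\eps_0m}\le C$. For $n\ge m$, we apply (\ref{ruin}) to the last $m$ steps, and get $p_n(z,1)\le Cp_{n-m}(z,\ell)\le C\ell(h)$.\qed

\noindent{\bf Proof of (b).} For $t\ge m$, let $\Gamma_t$ be the centred Gaussian density on $\R^k$ with covariance $t\,{\rm Id}$, and put $w_t(y):=t^{-k/2}\ee^{-|y|/\sqrt t}$. We have
\begin{gather*}
\sup_{|y'-y|\le r}|\nabla^i\Gamma_t(y')|\le Ct^{-i/2}w_t(y)\quad(0\le i\le3),\qquad
|\Gamma_{t+1}-\Gamma_t-\tfrac12\Delta\Gamma_t|\le Ct^{-2}w_t,\\
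w_t\le C\,w_t*\Gamma_t,\qquad w_t(y+y')\le w_t(y)\,\ee^{|y'|/L}.
\end{gather*}
Define
$$\Theta:=\sup\big\{(n+t)^{k/2}\,p_n(z,w_t):\ z\in[0,L]\times\R^k,\ 0\le n\le T,\ t\ge m\big\}.$$
By (a), $\Theta$ is finite for each $L$. We show that $\Theta\le C$.

Fix $n$ and $t$. Put $t_j:=t+n-j$ and $a_j:=p_j(z,\bar\phi\,\Gamma_{t_j})$. We apply (\ref{real}) with $g=\Gamma_{t_{j+1}}$, and use $\bar\phi\ge0$ at the exit points. Since $t_{j+1}\ge L^2$, we obtain
$$a_{j+1}\le(1+C/T)\,a_j+C\big(L^{-4}+L^{-2}t_{j+1}^{-1/2}\big)\,p_j(z,w_{t_{j+1}}).$$
Here $p_j(z,w_{t_{j+1}})\le\Theta\,(n+t-1)^{-k/2}$, and
$$\sum_{j<n}\big(L^{-4}+L^{-2}t_{j+1}^{-1/2}\big)\le L^{-1}+2L^{-2}\sqrt T\le3L^{-1/2}.$$
Also $a_0\le C(n+t)^{-k/2}$. It follows that
\begin{equation}\label{boot}
p_n(z,\ell\,\Gamma_t)\le C(1+L^{-1/2}\Theta)(n+t)^{-k/2}.
\end{equation}
The function $w_t$ is dominated by a mixture of translates of $\Gamma_t$ of bounded total mass. By translation invariance in $y$, (\ref{boot}) also holds with $w_t$ in place of $\Gamma_t$.

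If $n\ge m$, then (\ref{ruin2}) gives $p_n(z,w_t)\le Cp_{n-m}(z,\ell\,w_t)$, and $n-m+t\ge(n+t)/2$. If $n<m$, then $p_n(z,w_t)\le Ct^{-k/2}\le C(n+t)^{-k/2}$. Altogether, $\Theta\le C(1+L^{-1/2}\Theta)$. Hence $\Theta\le C$ for large $L$.

We now apply (\ref{local}) to the last $m$ steps. For $m\le n\le T$, this gives
\begin{equation}\label{flat}
p_n(z,Q)\le CL^{-1}p_{n-m}\big(z,w_m(\cdot-y_Q)\big)\le CL^{-1}n^{-k/2}.
\end{equation}

It remains to gain the two factors $\ell$. Let $n\ge3m$. By (\ref{ruin}) for the first $m$ steps and (\ref{flat}) for the next $n-2m$, we have $p_{n-m}(z,Q')\le C\ell(h)L^{-1}n^{-k/2}$ for every unit cube $Q'$.

Condition on the last $m$ increments. To end in $Q$, the walk must lie at time $n-m$ in a translate of $Q$ determined by these increments. To survive as well, the reversed sequence of increments, subtracted from $h'$, must stay in $[-1,L+1]$. By (\ref{ruin}), the latter event has probability at most $C\ell(h')$. This proves (b).\qed

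\noindent{\bf Proof of (c).} We repeat the last steps for the height alone, with (a) in place of the bound on $\Theta$. For $3m\le n\le T$, this gives
$$p_n(z,[h',h'+1]\times\R^k)\le C\ell(h)\ell(h')/L.$$
Hence $p_n(z,\ee^{-\rho x})\le C_\rho\ell(h)L^{-2}$. Since $\sum_{n\le T}I_n^{1/3}\le CT$, the terms with $n\ge3m$ contribute at most $C_\rho L\ell(h)\le C_\rho(1+L-h)$.

For the remaining terms, let $\varsigma:=\tau\wedge3m$. For large $L$, we have $\E\,\ee^{-\rho(S_1+\eps)}\ge1+c_\rho$. Moreover, $\ee^{-\rho x}\le C_\rho(L+2r-x)/L$ on $[-r,L+r]$. By optional stopping,
$$c_\rho\sum_{n<3m}\E_z[\ee^{-\rho H_n};\,\tau>n]\le\E_z\,\ee^{-\rho H_\varsigma}\le\frac{C_\rho}L\,\E_z(L+2r-H_\varsigma)\le\frac{C_\rho(1+L-h)}L .$$
For these $n$, we have $I_n^{1/3}\le L$ and $\ee^{\eps_0n}\le C$, so the first bound in (c) follows. Only $|\eps|\le CL^{-2}$ was used about the drift. The second bound is thus obtained by replacing $H$ with $L-H$.\qed

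\end{document}
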